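\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,thm-restate,titlesec}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{0.5em}{}[.]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mP}{\mathcal{P}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Res}{Res}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}

\title{Linear-exponential equations over any fixed set of primes are decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

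\begin{document}
\maketitle

\begin{abstract}
We show that for every finite set of primes there is an algorithm that decides whether a system of linear equations in integers and powers of these primes has a solution. This was known for at most two primes. By a reduction of Dong and Shafrir, S-unit equations over modules of any fixed positive characteristic are then decidable. The underlying result is that, for every number field and every finite set $S$ of its places, there is an algorithm that solves S-unit equations in arbitrarily many unknowns. The algorithm depends on two integers, which we prove to exist but do not determine. It also follows that the first-order theory of $\langle\Z;+\rangle$ with finitely many power predicates is decidable. When the reciprocals of the logarithms of the bases are linearly independent over $\Q$, so is the existential theory with order, and with it the multi-dimensional Skolem Problem in the corresponding characteristics.
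\end{abstract}

\section{Introduction and Main Results}

A \emph{linear-exponential system} over the primes $p_1,\ldots,p_k$ is a finite system of equations
\[
a_1q_1^{e_1}+\cdots+a_nq_n^{e_n}+b_1y_1+\cdots+b_my_m=c
\]
with integer coefficients, bases $q_i\in\{p_1,\ldots,p_k\}$, and unknowns $e_i\in\N$, $y_j\in\Z$. Such systems govern the Skolem Problem in positive characteristic and its relatives. Building on Derksen~\cite{Der} and Derksen and Masser~\cite{DM}, Dong and Shafrir studied linear recurrence sequences~\cite{DSsk}, their multi-dimensional versions~\cite{DSmd}, and S-unit equations~\cite{DSmod} in characteristic $T>0$. In each case the set of zeros is an intersection of computable \emph{$p$-normal sets}, one for each prime $p\mid T$, and these sets are parametrized linearly by integers and powers of $p$. Emptiness of the intersection is decidable in dimension one~\cite{DSsk}. It is also decidable when $T$ has at most two prime divisors, because Karimov, Luca, Nieuwveld, Ouaknine and Worrell~\cite{KLNOW} solved linear-exponential systems over two primes using Baker's method. The case of three or more primes is stated as open in~\cite{DSmod,DSmd}.

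The difficulty lies with S-unit equations in characteristic zero. Let $K$ be a number field, $S$ a finite set of places containing the Archimedean ones, and $U$ the group of $S$-units. For $a_1,\ldots,a_n\in K^*$, a solution of
\begin{equation}\label{eq:unit}
a_1u_1+\cdots+a_nu_n=1,\qquad u_1,\ldots,u_n\in U,
\end{equation}
is \emph{non-degenerate} if no non-empty subsum on the left vanishes. By the Subspace Theorem there are finitely many such solutions~\cite{Ev84,vdPS}, and their number can be bounded explicitly~\cite{ESS}. Their size, however, has been bounded effectively only in special cases, notably $n=2$ (see~\cite{EG}), and $n\le4$ with $|S|\le3$~\cite{Vo83,BB}.

Our main result settles the decidability question for every set of primes.

\begin{thrm}\label{thm:main}
Let $p_1,\ldots,p_k$ be primes and let $T$ be a positive integer.
\begin{enumerate}[nosep,label=(\roman*)]
\item It is decidable whether a given linear-exponential system over $p_1,\ldots,p_k$ has a solution.
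\item Given a Laurent polynomial ring over $\Z/T\Z$, a finitely presented module over it, and elements $m_0,\ldots,m_n$ of the module, it is decidable whether $x_1m_1+\cdots+x_nm_n=m_0$ has a solution in monomials $x_1,\ldots,x_n$.
\end{enumerate}
\end{thrm}

We deduce it from a general theorem on Equation~\eqref{eq:unit}. Here $h$ is the absolute logarithmic height.

\begin{thrm}\label{thm:unit}
For every $K$ and $S$ there is a computable function $C\colon\N\to\N$ such that, for all $n$ and all $a_1,\ldots,a_n\in K^*$, every non-degenerate solution of~\eqref{eq:unit} satisfies
\[
\max_i h(u_i)\le C(n)\big(1+h(a_1)+\cdots+h(a_n)\big).
\]
In particular, there is an algorithm that, given $n$ and $a_1,\ldots,a_n$, lists all non-degenerate solutions.
\end{thrm}

In these theorems the primes, the number $T$ and the pair $(K,S)$ are fixed, and everything else is input. The program computing $C$ contains two integers that depend only on $(K,S)$, and our proof does not say what they are. So we prove decidability, but we obtain neither an explicit height bound nor one algorithm for all $S$. For a bounded number of terms, decidability in this sense already follows from~\cite{Ev84}, since one ineffective constant can be built into a program. But the Subspace Theorem gives a new ineffective constant for each $n$, and does not prevent these from outgrowing every computable function. The point of Theorem~\ref{thm:unit} is that finitely much information suffices for all $n$.

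We also obtain results on arithmetic theories. Write $\alpha^{\N}=\{1,\alpha,\alpha^2,\ldots\}$. The \emph{multi-dimensional Skolem Problem} asks whether a given map from $\N^n$ to a finitely presented commutative ring, satisfying a linear recurrence in each coordinate, takes the value zero~\cite{DSmd}.

\begin{thrm}\label{thm:logic}
Let $\alpha_1,\ldots,\alpha_k\ge2$ be pairwise multiplicatively independent integers.
\begin{enumerate}[nosep,label=(\roman*)]
\item The first-order theory of $\langle\Z;0,1,+,\alpha_1^{\N},\ldots,\alpha_k^{\N}\rangle$ is decidable.
\item Suppose that $1/\log\alpha_1,\ldots,1/\log\alpha_k$ are linearly independent over $\Q$. Then the existential theory of $\langle\Z;0,1,<,+,\alpha_1^{\N},\ldots,\alpha_k^{\N}\rangle$ is decidable. If the $\alpha_i$ are the prime divisors of $T$, then so is the multi-dimensional Skolem Problem in characteristic $T$.
\end{enumerate}
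\end{thrm}

For $k=2$, part~(i) is due to Hieronymi, Reitmeir and Wang~\cite{HRW}, whose axiomatization we use, and part~(ii) is due to~\cite{KLNOW,DSmd}. With order, the full theory is undecidable~\cite{HS}. The hypothesis in~(ii), anticipated in~\cite{HRW}, holds for all primes under Schanuel's conjecture. We cannot verify it for $2,3,5$. We do prove that it holds for primes $\alpha_1,\ldots,\alpha_k$ whenever each $\alpha_i$ avoids a finite set depending on $\alpha_1,\ldots,\alpha_{i-1}$ (Lemma~\ref{lem:generic}). All our other results are unconditional.

\paragraph*{Overview of main contributions and proof structure.}
Put $s=|S|$. We study sums of $S$-units, with coefficients of small height, that are much smaller than their largest term at some place of $S$. We call them \emph{$(N,B)$-approximations}: $N$ bounds the complexity of the sum and how weak the cancellation may be, and $B$ says how small the coefficients are. A \emph{chain} is a sequence of approximations of rapidly growing size. The formal definition is Definition~\ref{def:approx}.

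Arguments of Thue--Siegel--Roth type effectively exclude long chains. The first obstacle is that the excluded length normally grows with $N$. We show that it can be made to depend on $S$ alone.

\begin{restatable}{prop}{propchain}\label{prop:chain}
Given $K$, $S$ and $N$, one can compute an integer $B_0(N)$ such that there is no $(N,B_0(N))$-chain of length $s^2+1$.
\end{restatable}

The reason is that the values of monomials in $S$-units vary in only $s$ logarithmic directions, however many variables there are. Using only monomials whose values agree to relative precision $\delta$ costs a factor of order $\delta^s$ in the dimension of a space of auxiliary polynomials. Vanishing to relative order $\sigma$ along a product of $s+1$ hypersurfaces imposes a proportion of conditions of order only $\sigma^{s+1}$. So we can afford $\delta$ much smaller than $\sigma$.

The second obstacle is that short chains may still exist, with members of unknown size. But the maximal length of a chain is now a \emph{bounded} function of $N$, so it has a largest value that occurs infinitely often. An algorithm that knows this value, and a point after which it is never exceeded, can search for a chain that cannot be extended. Such a chain bounds all other approximations. This yields a computable form of Evertse's lower bound for sums of $S$-units~\cite{Ev84}.

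\begin{restatable}{prop}{proplower}\label{prop:lower}
For every $K$ and $S$ there is a computable function $C_0\colon\N\to\N$ with the following property. Let $n\le N$, $a_1,\ldots,a_n\in K^*$ and $u_1,\ldots,u_n\in U$, and suppose that no non-empty subsum of $\sum_i a_iu_i$ vanishes. Then for every $v\in S$,
\[
\log\Big|\sum_i a_iu_i\Big|_v\ \ge\ \max_i\log|a_iu_i|_v-\frac1N\max_i h(u_i)-C_0(N)\Big(1+\sum_i h(a_i)\Big).
\]
\end{restatable}

Several ingredients have well-known ancestors. Controlling all approximations by one exceptional approximation is the Thue--Siegel principle; see Bombieri~\cite{Bo82}, and~\cite{Bo93} for its use on multiplicative groups. Exploiting approximate group relations between the points is the idea of Vojta's method~\cite{Vo91,Fa}. In R\'emond's version for tori~\cite{Re}, the number of points grows with the dimension and the points must lie in a common narrow cone; Proposition~\ref{prop:chain} has neither restriction. Our Lemma~\ref{lem:zero} is a weak form of Faltings's product theorem~\cite{Fa,Ev95}, of which we include a short proof.

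\section{Preliminaries}\label{sec:prelim}

\subsection{Heights}
Let $\kappa=[K:\Q]$. For a place $w$ of $K$, let $|\cdot|_w$ extend the standard absolute value on $\Q$ below $w$, and put $\mu_w=[K_w:\Q_w]/\kappa\in[1/\kappa,1]$. For $x\in K^*$ we have the product formula $\sum_w\mu_w\log|x|_w=0$, and $h(x)=\sum_w\mu_w\max(0,\log|x|_w)$. Hence
\begin{equation}\label{eq:liouville}
\big|\log|x|_w\big|\le\kappa h(x)\ \text{ for all }w,\qquad\text{and}\qquad \max_{w\in S}\log|u|_w\ge h(u)/s\ \text{ for }u\in U.
\end{equation}
For a non-zero polynomial or vector $P$ over $K$, let $\|P\|_w$ be the largest absolute value of a coefficient, and $h(P)=\sum_w\mu_w\log\|P\|_w$. This height is non-negative and invariant under scaling. It does not increase when terms are deleted, and it bounds the height of the ratio of any two non-zero coefficients. We use two standard facts.

\begin{lem}[{Gelfond's inequality, \cite[Theorem~1.6.13]{BG}}]\label{lem:gelfond}
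If $P=F_1\cdots F_t\neq0$, then $|h(P)-\sum_i h(F_i)|$ is at most the sum of the partial degrees of $P$.
\end{lem}

\begin{lem}[{Siegel's lemma, \cite[Corollary~2.9.9]{BG}}]\label{lem:siegel}
Consider $R_1$ homogeneous linear equations over $K$ in $R_2>R_1$ unknowns, such that the vector of all coefficients has height at most $h_0$. There is a non-zero solution over $K$ of height at most $\frac{R_1}{R_2-R_1}(h_0+\log R_2)+\log|\operatorname{disc}K|$.
\end{lem}

\subsection{The Index}
Let $X_1,\ldots,X_m$ be blocks of variables, and let $d_1,\ldots,d_m$ be positive integers. For a multi-index $\lambda=(\lambda_1,\ldots,\lambda_m)$, put $\wt(\lambda)=\sum_j|\lambda_j|/d_j$, where $|\lambda_j|$ is the sum of the entries in block $j$. Let $\partial_\lambda$ be the divided derivative, so that $\partial_\lambda X^a=\binom a\lambda X^{a-\lambda}$. The \emph{index} $\ind_x(P)$ of a polynomial at a point $x$ is the least weight of a $\lambda$ with $\partial_\lambda P(x)\ne0$. It is a valuation on the polynomial ring, and $\ind_x(\partial_\lambda P)\ge\ind_x(P)-\wt(\lambda)$.

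\subsection{Approximations and Chains}
The \emph{terms} of $g=\sum_a g_aX^a$ at a point $x$ are the numbers $g_ax^a$ with $g_a\neq0$.

\begin{defn}\label{def:approx}
Let $N,H$ be positive integers and $B\ge1$. An \emph{$(N,B)$-approximation} of \emph{dimension} $n$ and \emph{scale} $H$ is a triple $(x,g,v)$, with $x\in U^n$, $g$ a non-zero polynomial over $K$ in $n$ variables, and $v\in S$, such that:
\begin{enumerate}[nosep,label=(A\arabic*)]
\item $n\le N$, $g$ has degree at most $N$ in each variable, and every coordinate of $x$ has height less than $NH$;
\item $h(g)+1<H/B$;
\item no non-empty subsum of the terms of $g$ at $x$ vanishes;
\item $|g(x)|_v<e^{-H/N}\max_a|g_ax^a|_v$.
\end{enumerate}
An \emph{$(N,B)$-chain} of length $m$ is a sequence of $m$ such approximations whose scales satisfy $H_{j+1}\ge BH_j$. Their dimensions, polynomials and places may differ.
\end{defn}

By (A2) we have $H>B$, and by (A4) there is no approximation of dimension zero. An $(N,B)$-approximation or chain remains one when $N$ is increased or $B$ is decreased. For integers $N$ and $B$, the chains can be recursively enumerated, because the conditions involving real numbers are strict inequalities between computable reals.

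\section{A Computable Bound for Sums of S-Units}

In this section we prove Propositions~\ref{prop:chain} and~\ref{prop:lower}, and Theorem~\ref{thm:unit}. We first show that some member of a long chain satisfies an algebraic relation of bounded degree and small height. We then use that relation to lower its dimension.

\subsection{A Zero Lemma}

\begin{lem}\label{lem:zero}
Given $M\in\N$ and a rational $\theta\in(0,1]$, one can compute $C\geq 1$ with the following property. Let $X_1,\ldots,X_m$ be possibly empty blocks with $M$ variables in total, and let $d_j\ge Cd_{j+1}$ for $j<m$. Let $P\neq0$ be a polynomial over $K$ of degree at most $d_j$ in each variable of $X_j$, and suppose $\ind_x(P)\ge\theta$ at a $K$-point $x=(x_1,\ldots,x_m)$. Then for some $j$ there is a non-zero $f\in K[X_j]$, of degree at most $C$ in each variable, such that
\[
f(x_j)=0\qquad\text{and}\qquad d_j\,h(f)\le C\,(h(P)+d_1).
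\]
\end{lem}

\begin{proof}
We use induction on $M$, the case $M=0$ being vacuous. Implied constants are computable from $M$. Delete from $P$ the irreducible factors that do not vanish at $x$. This preserves the index and, by Lemma~\ref{lem:gelfond}, increases the height by $O(d_1)$ at most. So we may assume $P=\prod_F F^{e_F}$, where the $F$ are pairwise non-proportional irreducible polynomials vanishing at $x$. Let $j(F)$ be the first block that has a variable occurring in $F$.

\textbf{Case 1:} $e_F>\theta d_j/2$ for some $F$, where $j=j(F)$. If $F$ involved a later block, then $e_F\le d_j/C$, which is impossible for $C\ge2/\theta$. So $F\in K[X_j]$. Its partial degrees are at most $d_j/e_F<2/\theta$, and $e_Fh(F)\le h(P)+O(d_1)$ by Lemma~\ref{lem:gelfond}. We take $f=F$.

\textbf{Case 2:} $e_F\le\theta d_{j(F)}/2$ for all $F$. For each $F$, choose a variable of block $j(F)$ that occurs in $F$, and let $P_F$ be the $e_F$-th divided derivative of $P$ in that variable. Then $F\nmid P_F$ and $\ind_x(P_F)\ge\theta/2$. Let $t\le Md_1$ be the number of factors $F$. Since $t$ hyperplanes cannot cover $\{0,\ldots,t\}^t$, there are integers $0\le c_F\le t$ such that $P^*=\sum_Fc_FP_F$ is coprime to $P$. We have $\ind_x(P^*)\ge\theta/2$.

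Choose a variable $Y$ occurring in $P$, say in block $i$, and put $r=\deg_YP+\deg_YP^*$, so $1\le r\le2d_i$. The resultant $Q=\Res_Y(P,P^*)$ is a non-zero polynomial in $M-1$ variables. It is the determinant of the $r\times r$ Sylvester matrix, so its degree in each variable of block $j$ is at most $rd_j$. At a finite place, $\|Q\|_w\le\|P\|_w^r$. At an Archimedean place, the sum of the absolute values of all coefficients in a row is at most $e^{O(d_1)}\|P\|_w$, and the product of these row sums bounds $\|Q\|_w$. Thus $h(Q)\le r(h(P)+O(d_1))$.

Let $y$ be the $Y$-coordinate of $x$, and $x'$ the point formed by the other coordinates. The resultant is invariant under translation of $Y$, so we may form the matrix using powers of $Y-y$. Each row lists the coefficients of a multiple of $P$ or $P^*$. Hence the entries in the column of $(Y-y)^l$ have index at least $\max(0,\theta/2-l/d_i)$ at $x'$. This bound is non-increasing in $l$, so
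\[
\ind_{x'}(Q)\ge\sum_{l=0}^{r-1}\max\Big(0,\frac\theta2-\frac l{d_i}\Big)\ge\frac r{2d_i}\sum_{l=0}^{2d_i-1}\max\Big(0,\frac\theta2-\frac l{d_i}\Big)\ge\frac{r\theta^2}{16}.
\]
With respect to $rd_1,\ldots,rd_m$, the index of $Q$ is therefore at least $\theta^2/16$. Apply the induction hypothesis to $Q$ with these degrees, and cancel $r$ from the resulting height bound.
\end{proof}

\subsection{From a Chain to an Algebraic Relation}
In this subsection and the next, implied constants are computable from $K$, $S$ and $N$ alone, and $J=(N+1)^N$.

\begin{lem}\label{lem:relation}
Given $N$, one can compute an integer $E\ge N$ with the following property. If $B\ge E$, then every $(N,B)$-chain of length $s^2+1$ has a member $(x,g,v)$, of scale $H$ say, such that $f(x)=0$ for some non-zero polynomial $f$ over $K$ with degree at most $E$ in each variable and $h(f)+1<EH/B$.
\end{lem}

\begin{proof}
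Some $m=s+1$ members of the chain share the same place $v$. Denote them by $(x_j,g_j,v)$, with dimensions $n_j$ and increasing scales $H_j$, for $1\le j\le m$. Scale each $g_j$ to have a coefficient equal to $1$. Put
\[
\varepsilon=\frac1{2NJ},\qquad C_1=mN^2\kappa,\qquad \sigma=\frac1q,\qquad\delta=\frac{\varepsilon\sigma}{4\kappa s},\qquad\rho=\frac12\Big(\frac{\delta}{3C_1}\Big)^s,
\]
where $q>N$ is the least integer for which
\begin{equation}\label{eq:sigma}
(N^2\sigma)^{s+1}\le\rho.
\end{equation}
Such a $q$ exists because $\rho$ is a constant multiple of $\sigma^s$. All these parameters depend only on $K$, $S$ and $N$. Let $D=qH_1\cdots H_m$, $d_j=D/H_j$ and $k_j=\sigma d_j\in\N$. Then $d_j\ge Bd_{j+1}$ and $1\le d_1<D/B$. Write $x=(x_1,\ldots,x_m)$, and let $X_j$ be a block of $n_j$ variables.

\textbf{Step 1:} we select monomials whose values at $x$ are close. Let $V_j$ be the space of polynomials in $X_j$ of degree less than $d_j$ in each variable. The space $V=V_1\otimes\cdots\otimes V_m$ has dimension $R=\prod_jd_j^{n_j}$, and $\log R=O(d_1)$. By (A1) and~\eqref{eq:liouville}, every monomial $X^a\in V$ satisfies $|\log|x^a|_w|\le C_1D$ for $w\in S$. Cover $[-C_1D,C_1D]$ by at most $3C_1/\delta$ intervals of length $\delta D$. By the pigeonhole principle there is a set $\mA$ of at least $2\rho R$ exponents on which $\log|x^a|_w$ varies by at most $\delta D$, for each $w\in S$. Put $M_w=\max_{a\in\mA}|x^a|_w$, so $M_w=1$ for $w\notin S$. The product formula for any one $x^a$, $a\in\mA$, gives
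\begin{equation}\label{eq:slab}
\sum_w\mu_w\log M_w\le s\delta D=\frac{\varepsilon\sigma D}{4\kappa}.
\end{equation}

\textbf{Step 2:} we construct the auxiliary polynomial. Let $W_j\subseteq V_j$ consist of the products of $g_j^{k_j}$ with polynomials of degree less than $d_j-Nk_j$ in each variable. Its codimension is
\[
d_j^{n_j}\big(1-(1-N\sigma)^{n_j}\big)\le N^2\sigma\,d_j^{n_j}.
\]
Let $W=\sum_jV_1\otimes\cdots\otimes W_j\otimes\cdots\otimes V_m$. Then $V/W=\bigotimes_j(V_j/W_j)$, so by~\eqref{eq:sigma} the codimension of $W$ is at most $\rho R$.

Choose a basis of $W$ among the polynomials $g_j^{k_j}X^b$. By (A2), the vector of all coefficients of the basis has height at most $\sum_jk_j(h(g_j)+O(1))=O(D/B)$. Requiring an element of $W$ to be supported on $\mA$ imposes $R-|\mA|\le(1-2\rho)R$ linear equations on at least $(1-\rho)R$ unknowns. By Lemma~\ref{lem:siegel} there is a non-zero
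\[
P=\sum_{a\in\mA}p_aX^a\in W\qquad\text{with}\qquad h(P)=O(D/B).
\]

\textbf{Step 3:} we find a zero of $g_j$ near $x_j$. Write $x_j=(x_{j1},\ldots,x_{jn_j})$, and consider
\[
G(z)=g_j\big(x_{j1}z,\ x_{j2}z^{N+1},\ \ldots,\ x_{jn_j}z^{(N+1)^{n_j-1}}\big).
\]
This polynomial has degree less than $J$, and its non-zero coefficients are the terms of $g_j$ at $x_j$. Put $r=3e^{-H_j/(NJ)}$. As $H_j>B\geq E$, we have $r\le1$ if $E$ is large enough.

Suppose that every root $z$ of $G$ in an algebraic closure of $K_v$ satisfies $|z-1|_v\ge r$. Then $1+|z|_v\le3|z-1|_v/r$ for each root. Factoring $G$ gives $\|G\|_v\le(3/r)^J|G(1)|_v=e^{H_j/N}|g_j(x_j)|_v$, contrary to (A4). So some root satisfies $|z-1|_v<r$. Put $\zeta_{ji}=z^{(N+1)^{i-1}}$, and denote coordinatewise products by $\circ$. For $E$ large enough,
\begin{equation}\label{eq:near}
g_j(x_j\circ\zeta_j)=0\qquad\text{and}\qquad|\zeta_{ji}-1|_v\le2^Jr\le e^{-\varepsilon H_j}.
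\end{equation}

\textbf{Step 4:} we show that $\ind_x(P)\ge\sigma/2$. Let $Q(Z)=P(x\circ Z)$ and $\zeta=(\zeta_1,\ldots,\zeta_m)$. Since $P$ lies in the ideal generated by the $g_j^{k_j}$, we have $\ind_\zeta(Q)\ge\sigma$. Let $\wt(\lambda)<\sigma/2$, and put
\[
y=x^\lambda\,\partial_\lambda P(x)=\partial_\lambda Q(\mathbf 1)=\sum_{a\in\mA}\binom a\lambda p_ax^a\in K.
\]
At finite places $|y|_w\le\|P\|_wM_w$. At Archimedean places the same holds with an extra factor $e^{O(d_1)}$.

At $v$ we use instead the Taylor expansion $y=\sum_\nu(\partial_\nu\partial_\lambda Q)(\zeta)\,(\mathbf 1-\zeta)^\nu$. It has at most $R$ non-zero summands, all with $\wt(\nu)>\sigma/2$. Since $H_j=D/d_j$, the estimate~\eqref{eq:near} gives $|(\mathbf 1-\zeta)^\nu|_v\le e^{-\varepsilon D\wt(\nu)}$. Also $|\zeta_{ji}|_v\le2$. Therefore
\[
|y|_v\le e^{O(d_1)}e^{-\varepsilon\sigma D/2}\,\|P\|_vM_v.
\]
If $y\ne0$, the product formula, the bound $\mu_v\ge1/\kappa$ and~\eqref{eq:slab} yield
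\[
0\le h(P)+O(d_1)+\frac{\varepsilon\sigma D}{4\kappa}-\frac{\varepsilon\sigma D}{2\kappa}=O(D/B)-\frac{\varepsilon\sigma D}{4\kappa}.
\]
This is false when $B\geq E$ and $E$ is large enough. So $y=0$, and $\ind_x(P)\ge\sigma/2$.

Finally, apply Lemma~\ref{lem:zero} with $\theta=\sigma/2$ and $M=\sum_jn_j\le mN$. Its condition on the degrees holds for $E$ large enough. We obtain $j$ and $f\ne0$ of degree $O(1)$ with $f(x_j)=0$ and $h(f)=O(D/(Bd_j))=O(H_j/B)$. Since $1<H_j/B$, the lemma follows. Every lower bound imposed on $E$ was computable from $K$, $S$ and $N$.
\end{proof}

\subsection{Lowering the Dimension}

\begin{lem}\label{lem:descent}
Given $N$, one can compute an integer $N'\ge N$ such that the following holds for all integers $L\ge N'$ and $B\ge N'L$. Let $(x,g,v)$ be an $(N,B)$-approximation of dimension $n$ and scale $H$. Suppose $f(x)=0$, where $f\ne0$ has degree at most $N$ in each variable and $h(f)+1<H/B$. Then there is an $(N',L/N')$-approximation or an $(N'L,B)$-approximation of dimension $n-1$ and scale $H$.
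\end{lem}

\begin{proof}
After deleting terms of $f$, we may assume that no proper non-empty subsum of its terms at $x$ vanishes. The support $A$ of $f$ has between $2$ and $J$ elements. Let $c\in\Z^n$ be the difference of two distinct elements of $A$. Below, $N'$ is chosen large in terms of the implied constants.

\textbf{Case 1:} $h(x^c)\le H/L$. We absorb this monomial into the coefficients of $g$. Dividing $c$ by the greatest common divisor of its entries, we may assume that it is primitive. There are finitely many possible $c$, so $c$ is the last row of a matrix in $\mathrm{GL}_n(\Z)$ which, like its inverse, has entries $O(1)$. Let $y_1,\ldots,y_n$ be the monomials in $x$ given by the rows. Then $h(y_i)=O(H)$ and $h(y_n)\le H/L$.

Rewrite the terms of $g(x)$ using the $y_i$, and group them according to the exponents of $y'=(y_1,\ldots,y_{n-1})$. For a monomial $u$ in $y'$ that clears negative exponents, we get $u\,g(x)=g'(y')$. Here $g'$ has degree $O(1)$, and its terms at $y'$ are $u$ times the sums of the groups. So (A3) is inherited. Moreover $h(g')+1\le h(g)+O(h(y_n)+1)=O(H/L)$.

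Let $\tau$ be a term of $g(x)$ of largest absolute value at $v$. The sum of its group is $\xi\tau$, where $\xi\ne0$ by (A3), and $h(\xi)=O(H/L)$. By~\eqref{eq:liouville} and $L\ge N'$, we have $|\xi|_v\ge e^{-H/(2N)}$. Hence
\[
|g'(y')|_v<e^{-H/N}|u\tau|_v\le e^{-H/(2N)}|u\xi\tau|_v.
\]
So $(y',g',v)$ is an $(N',L/N')$-approximation.

\textbf{Case 2:} $h(x^c)>H/L$. We replace $g$ by the dominant part of $f$. By~\eqref{eq:liouville}, there is $w\in S$ such that the linear form $\ell(a)=\log|x^a|_w$ satisfies $\ell(c)>H/(sL)$. Let $a^*$ maximize $\ell$ on $A$, and let $\Delta=\ell(a^*)-\min_A\ell>H/(sL)$.

There is an $\eta\in(0,1)$, computable from $N$, such that every subset of $A$ on which $\ell$ varies by at most $\eta\Delta$ lies in an affine hyperplane. Indeed, a subset not in a hyperplane has $n$ linearly independent differences. Cramer's rule then shows that the coefficients of $\ell$ are $O(\eta\Delta)$. This gives $\Delta=O(\eta\Delta)$, which is false for small $\eta$.

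Divide the interval $[\ell(a^*)-\eta\Delta,\ \ell(a^*))$ into $J$ equal half-open intervals. One of them contains no value of $\ell$ on $A$. Let $A'$ be the set of $a\in A$ whose value lies above this interval. Then $a^*\in A'\ne A$, the set $A'$ lies in an affine hyperplane, and $\ell(a)<\ell(a^*)-\eta\Delta/J$ for $a\in A\setminus A'$.

Let $f'$ be the part of $f$ supported on $A'$. By the minimality of $f$, no non-empty subsum of the terms of $f'$ at $x$ vanishes. Since $f(x)=0$ and $B\ge N'L$,
\[
|f'(x)|_w=\Big|\sum_{a\in A\setminus A'}f_ax^a\Big|_w\le Je^{\kappa h(f)}e^{-\eta\Delta/J}|f_{a^*}x^{a^*}|_w<e^{-H/(N'L)}|f_{a^*}x^{a^*}|_w.
\]
As $A'$ lies in a hyperplane, there is an invertible monomial change of variables, with exponents $O(1)$, that turns $f'$ into a monomial times a polynomial $g'$ in $n-1$ variables. This $g'$ has degree $O(1)$ and the same coefficients as $f'$. The corresponding point $y'\in U^{n-1}$ has coordinates of height $O(H)$. So $(y',g',w)$ is an $(N'L,B)$-approximation.
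\end{proof}

We can now bound the length of chains.

\propchain*

\begin{proof}
By recursion on $M$, we compute integers $b(M,N)$ such that no $(N,b(M,N))$-chain of length $s^2+1$ has dimensions summing to at most $M$. We can take $b(0,N)=1$.

For $M\ge1$, let $E$ be given by Lemma~\ref{lem:relation} for $N$, and let $E'$ be given by Lemma~\ref{lem:descent} for $E$. Put
\[
L=E'\,b(M-1,E'),\qquad B=\max\big(E'L,\ b(M-1,E'L)\big),\qquad b(M,N)=EB.
\]
Suppose there is an $(N,EB)$-chain of length $s^2+1$ and total dimension at most $M$. By Lemma~\ref{lem:relation}, some member, of scale $H$, satisfies a relation $f$ with degrees at most $E$ and $h(f)+1<H/B$. The chain is also an $(E,B)$-chain, so Lemma~\ref{lem:descent} replaces this member by one of the same scale and smaller dimension. The result is an $(E',L/E')$-chain or an $(E'L,B)$-chain of total dimension at most $M-1$. The first contradicts the choice of $L$, and the second that of $B$.

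We take $B_0(N)=b((s^2+1)N,N)$.
\end{proof}

\subsection{From Chains to Single Approximations}
Everything so far has been effective. The next proof contains the only non-constructive step towards Theorems~\ref{thm:main}--\ref{thm:logic}.

\begin{lem}\label{lem:none}
For every $K$ and $S$ there is a computable function $B_1$ such that, for every $N$, there is no $(N,B_1(N))$-approximation.
\end{lem}

\begin{proof}
Let $r(N)$ be the maximal length of an $(N,B_0(N))$-chain, the empty chain being allowed. By Proposition~\ref{prop:chain}, $0\le r(N)\le s^2$. Let $r_*=\limsup_Nr(N)$, and choose $N_*$ such that $r(N)\le r_*$ for all $N\ge N_*$.

The following algorithm has the two integers $r_*$ and $N_*$ built in. On input $N$, search simultaneously for an integer $N'\ge\max(N,N_*)$ and an $(N',B_0(N'))$-chain of length $r_*$. The search terminates, because chains can be enumerated and $r(N')=r_*$ for infinitely many $N'$. Let $H_*$ be the last scale of the chain found, or $1$ if $r_*=0$. Output $B_1(N)=B_0(N')H_*$.

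An $(N,B_1(N))$-approximation would be an $(N',B_0(N'))$-approximation of scale greater than $B_0(N')H_*$. Appending it to the chain would give $r(N')>r_*$, contrary to $N'\ge N_*$.
\end{proof}

\proplower*

\begin{proof}
Put $g=\sum_ia_iX_i$ and $A=1+\sum_ih(a_i)$, so that $h(g)+1\le A$. Let $H$ be the least integer greater than both $\max_ih(u_i)$ and $B_1(N)A$. Then $(u,g,v)$ satisfies (A1)--(A3) with $B=B_1(N)$. By Lemma~\ref{lem:none}, it violates (A4). Since $H\le\max_ih(u_i)+2B_1(N)A$, the claim holds with $C_0=2B_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
Let $u_i$ have the largest height among $u_1,\ldots,u_n$. By~\eqref{eq:liouville}, there is $v\in S$ with $\log|a_iu_i|_v\ge h(u_i)/s-\kappa h(a_i)$. Put $N=\max(n,2s)$ and $A=1+\sum_jh(a_j)$. As the sum in~\eqref{eq:unit} equals $1$, Proposition~\ref{prop:lower} gives
\[
0\ge\frac{h(u_i)}{2s}-\big(\kappa+C_0(N)\big)A.
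\]
We take $C(n)=2s(\kappa+C_0(N))$. The finitely many elements of $U$ below a given height can be listed effectively, which gives the algorithm.
\end{proof}

\section{Linear-Exponential Equations over Many Primes}

In this section we prove Theorems~\ref{thm:main} and~\ref{thm:logic}. Fix integers $\alpha_1,\ldots,\alpha_k\ge2$. We apply Theorem~\ref{thm:unit} with $K=\Q$ and with $S$ consisting of $\infty$ and the primes dividing $\alpha_1\cdots\alpha_k$. Each variable $z_i$ below has a prescribed base $q_i\in\{\alpha_1,\ldots,\alpha_k\}$ and stands for $q_i^{e_i}$, with $e_i\in\N$.

\subsection{Equations}

\begin{lem}\label{lem:equation}
Consider an equation $a_0+a_1z_1+\cdots+a_nz_n=0$ with integer coefficients, not all zero.
\begin{enumerate}[nosep,label=(\roman*)]
\item One can compute a Presburger formula defining the set of its solutions $(e_1,\ldots,e_n)$.
\item If the $\alpha_i$ are pairwise multiplicatively independent, one can compute a finite list of conditions such that every solution satisfies one of them. Each condition has the form $z_i=q_i^c$, or the form $z_i=q_i^cz_j$ with $i\ne j$ and $q_i=q_j$, where $c\in\N$.
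\end{enumerate}
\end{lem}

\begin{proof}
Put $z_0=1$ and discard the terms with coefficient zero. A tuple is a solution exactly when the remaining terms can be partitioned into minimal vanishing subsums. Each of these has at least two terms. If $I$ indexes one of them and $j\in I$, then $(z_i/z_j)_{i\in I\setminus\{j\}}$ is a non-degenerate solution of $\sum_{i\in I\setminus\{j\}}(-a_i/a_j)u_i=1$. By Theorem~\ref{thm:unit}, it lies in a computable finite list. Conversely, each member of that list makes the subsum vanish.

By unique factorization, prescribing a ratio $z_i/z_j$ amounts to linear equations in $e_i$ and $e_j$. This proves~(i). For~(ii), a prescribed ratio $z_i/z_j$ determines $z_i$ if $j=0$ or $q_i\ne q_j$, and it determines $e_i-e_j$ if $q_i=q_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Using the Smith normal form, eliminate the integer unknowns $y_j$ from the system. What remains is a system of linear equations and congruences in the powers $z_i$. Powers are eventually periodic modulo any integer, so each congruence is effectively Presburger-definable in the exponents. So is each equation, by Lemma~\ref{lem:equation}(i). Part~(i) follows from the decidability of Presburger arithmetic.

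By~\cite[Theorem~1.4]{DSmod}, the problem in~(ii) is Turing equivalent to solving linear-exponential systems over the prime divisors of $T$. So~(ii) follows from~(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logic}(i)]
Hieronymi, Reitmeir and Wang~\cite{HRW} give a complete axiomatization of this theory for every $k$. Its axioms are explicit except for the \emph{Mann axioms}. For each equation $a_1z_1+\cdots+a_nz_n=bz_{n+1}$ with non-zero integer coefficients, the Mann axiom lists the finitely many non-degenerate solutions in powers, up to a common factor if all bases are equal. Theorem~\ref{thm:unit} computes the possible vectors $(z_i/z_{n+1})_i$. Such a vector determines the solution if two bases differ, and determines it up to a common factor otherwise. So the axiomatization is computable, and a complete computably axiomatized theory is decidable.
\end{proof}

\subsection{Inequalities}
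Suppose now that the numbers $1/\log\alpha_i$ are linearly independent over $\Q$. Fix $D\ge1$ and consider the bases $\beta\in\{\alpha_1^D,\ldots,\alpha_k^D\}$. Kronecker's theorem says that the ray with direction $(1/\log\beta)_\beta$ is dense modulo $\Z^k$. Hence:
\begin{quote}
$(\ast)$ For all positive reals $(t_\beta)_\beta$, there is a sequence of reals $\lambda\to\infty$, with accompanying integers $g_\beta$, along which $\beta^{g_\beta}/(\lambda t_\beta)\to1$ for every $\beta$.
\end{quote}
Assign one of these bases to each coordinate of $\R_{>0}^n$. Call a point $z$ \emph{aligned} if $z_i/z_j\in\beta^{\Z}$ whenever $i$ and $j$ have the same base $\beta$. For $G\in\N$, call it \emph{$G$-aligned} if this is required only when $\beta^{-G}\le z_i/z_j\le\beta^G$. The following lemma plays the role of the two-base elimination argument in~\cite{KLNOW}.

\begin{lem}\label{lem:aligned}
An open convex cone $\Omega\subseteq\R_{>0}^n$ that contains a $G$-aligned point for every $G$ contains an aligned point.
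\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Take $G$-aligned points $z^{(G)}\in\Omega$ with largest coordinate $1$, and pass to a subsequence converging to a point $\tau$. Let $I=\{i\mid\tau_i>0\}\neq\emptyset$.

Suppose that two indices $i,j\in I$ have the same base $\beta$. Then $z^{(G)}_i/z^{(G)}_j$ is eventually a fixed power $\beta^c$. Intersect $\Omega$ with the hyperplane $z_i=\beta^cz_j$, drop the coordinate $i$, and apply the induction hypothesis.

Otherwise the indices in $I$ have distinct bases. By induction, the projection of $\Omega$ to the coordinates outside $I$ contains an aligned point. Lift it to $y\in\Omega$. Choose $t_\beta>0$ such that $y_j\in t_\beta\beta^{\Z}$ for all $j\notin I$ of base $\beta$. By $(\ast)$, there are $\lambda\to\infty$ and integers $g_\beta$ such that
\[
\eta_\beta=\frac{y_i+\lambda\tau_i}{t_\beta\beta^{g_\beta}}\longrightarrow1\qquad\text{for each $i\in I$, where $\beta$ is the base of $i$.}
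\]
Put $\eta_\beta=1$ for the other bases. Obtain $y'$ from $y$ by multiplying each coordinate $j\notin I$ of base $\beta$ by $\eta_\beta$. For large $\lambda$ in the sequence, $y'\in\Omega$. Since $\tau$ lies in the closure of the open convex cone $\Omega$, also $y'+\lambda\tau\in\Omega$. This point is aligned, as all its coordinates of base $\beta$ lie in $\eta_\beta t_\beta\beta^{\Z}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logic}(ii)]
We start with the reductions used in~\cite{KLNOW}. The formula $t\notin\alpha^{\N}$ is equivalent to $t<1\vee\exists z\in\alpha^{\N}\,(z<t<\alpha z)$. By quantifier elimination in Presburger arithmetic, it therefore suffices to solve systems of linear equations, congruences and inequalities $\ell(z)>b$ in powers $z_1,\ldots,z_n$. We use induction on $n$.

An inequality with $b<0$ splits into $\ell(z)>0$ and finitely many equations, so assume $b\ge0$. If a non-trivial equation is present, Lemma~\ref{lem:equation}(ii) gives finitely many substitutions, each of which removes a variable. Otherwise, use the eventual periodicity of powers to remove the congruences. In each of finitely many cases, either some exponent takes a fixed value and we apply induction, or $e_i=r_i+De_i'$ for all $i$, with known $r_i$ and $D$ and unconstrained $e_i'\in\N$. We are left with a system $Az>\boldsymbol b$, where $\boldsymbol b\ge0$, in non-negative powers of the bases $\beta=\alpha_i^D$.

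Let $\Omega=\{z\in\R_{>0}^n\mid Az>0\}$. A solution of the system is an aligned point of $\Omega$. Conversely, take an aligned point of $\Omega$, with its coordinates of base $\beta$ in $t_\beta\beta^{\Z}$. Multiply these coordinates by $\beta^{g_\beta}/t_\beta$, with $g_\beta$ as in $(\ast)$. For large $\lambda$ this gives a solution. So by Lemma~\ref{lem:aligned}, the system is unsolvable exactly when, for some $G$, the cone $\Omega$ has no $G$-aligned point. For each $G$ this can be tested by solving finitely many linear programs. Searching in parallel for a solution and for such a $G$ decides the system.

The multi-dimensional Skolem Problem in characteristic $T$ reduces to this existential theory for the prime divisors of $T$, by~\cite[Theorem~1.6]{DSmd} and the discussion following it.
\end{proof}

\subsection{The Independence Hypothesis}
The next lemma, applied to the span of $1/\log\alpha_1,\ldots,1/\log\alpha_{i-1}$, justifies the claim made after Theorem~\ref{thm:logic}. We use Waldschmidt's theorem that a matrix of logarithms of algebraic numbers has rank at least half its structural rank~\cite[Chapter~12]{Wa}. For primes it reads as follows: if the entries of a matrix $M(t)$ are rational linear forms in variables $t_p$ indexed by primes, then its rank at $t_p=\log p$ is at least half its maximal rank over all $t$.

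\begin{lem}\label{lem:generic}
A finite-dimensional $\Q$-subspace of $\R$ contains $1/\log p$ for only finitely many primes $p$.
\end{lem}

\begin{proof}
Suppose it does so for an infinite set $\mP$ of primes. Let $\xi_p\in\Q^d$ be the coordinates of $1/\log p$ in a basis. Let $F_e$ be the space of functions $p\mapsto f(\xi_p)$ on $\mP$, where $f$ is a real polynomial of degree at most $e$. This space is spanned by rational-valued functions. Let $\phi(e)$ be its dimension modulo finitely supported functions. As $1\le\phi(e)\le(e+1)^d$, there is an $e$ with $\phi(e+1)<2\phi(e)$. After removing finitely many primes, we may assume that no non-zero element of $F_{e+1}$ has finite support. Then $\dim F_e=\phi(e)$ and $\dim F_{e+1}=\phi(e+1)$. Moreover, there are disjoint finite sets $\mP_1,\mP_2\subset\mP$ such that restriction to either one is injective on $F_{e+1}$.

For $t\in\R^{\mP_1\cup\mP_2}$, consider the map
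\[
M(t)\colon F_{e+1}\to\R^{\mP_1\cup\mP_2}/F_e,\qquad \psi\mapsto t\psi.
\]
In rational bases, its entries are rational linear forms in $t$. If $t$ is the indicator function of $\mP_1$, then $M(t)$ is injective: an element of $F_e$ equal to $t\psi$ vanishes on $\mP_2$, so it is zero, and then $\psi$ vanishes on $\mP_1$. Thus the maximal rank is $\phi(e+1)$. For $t_p=\log p$, the kernel contains $\psi/\log p$ for every $\psi\in F_e$, because $1/\log p$ is linear in $\xi_p$. The rank is then at most $\phi(e+1)-\phi(e)<\phi(e+1)/2$, contradicting Waldschmidt's theorem.
\end{proof}

\end{document}
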